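\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{announced}{Theorem 9}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\vol}{\operatorname{vol}}

\title{Typical interval exchange transformations are mixing along the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Interval exchange transformations are never mixing. We show that in genus $g\ge2$ almost every one of them is mixing along the squares, and along any prescribed sequence whose exponent of convergence is less than $1-\frac1{2g}$. We also extend Weyl's metric equidistribution theorem to these transformations.
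\end{abstract}
\maketitle

\section*{(0). Introduction and Preliminaries}

No interval exchange transformation is mixing (Katok \cite{K}), and almost every one is rigid (Veech \cite{V2}). On the other hand, Avila and Forni \cite{AF} proved that almost every interval exchange which is not a rotation is weakly mixing. Its correlations therefore tend to zero along a sequence of density one, and Avila, Forni and Safaee \cite{AFS} obtained rates for their Ces\`aro averages.

That sequence depends on the transformation. Can one name the sequence first? For instance, is a typical interval exchange mixing along the squares, or along the powers of $2$? The averaged estimates do not decide this, since they allow all these times to be exceptional. As far as we know, the question was open for every explicitly given sparse sequence.

The closest results on prescribed sequences point the other way. Chaika \cite{C} showed that every sequence of density one contains a rigidity sequence for almost every interval exchange. Chaika and Davis \cite{CD} found thickness conditions which prevent a sequence from being mixing for any interval exchange. Among abstract systems, every sequence of density zero is mixing for some rigid transformation constructed for the purpose \cite{AA}.

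Let $\cA$ be an alphabet of $d$ letters and $\pi$ a pair of total orders $<_t,<_b$ on $\cA$ (top and bottom). We assume $\pi$ irreducible: no nonempty proper subset is an initial segment of both orders. Given $\lambda\in\R_+^\cA$, cut $I=[0,\sum\lambda_a)$ into intervals $I_a$ of lengths $\lambda_a$, in the top order. The map $T=T_{\pi,\lambda}$ rearranges them in the bottom order, translating $I_a$ by
\[
(\Omega_\pi\lambda)_a=\sum_{x<_ba}\lambda_x-\sum_{x<_ta}\lambda_x. \tag{0.1}
\]
The space $V=\Omega_\pi\R^\cA$ has dimension $2g$, where $g$ is the genus. We call $\pi$ a rotation if the two orders differ by a cyclic shift. Put
\[
\kappa=1-\frac1{2g}.
\]

\begin{theorem}\label{main}
Assume that $\pi$ is not a rotation. Let $\cN$ be an infinite set of positive integers such that
\[
\sum_{n\in\cN}n^{-\alpha}<\infty\quad\text{for some }\alpha<\kappa. \tag{0.2}
\]
Then for almost every $\lambda$ the map $T$ is mixing along $\cN$. That is, for all $f_1,f_2\in L^2(I)$ of mean zero,
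\[
\int_I f_1(T^nx)\overline{f_2(x)}\,dx\longrightarrow0\qquad(n\to\infty,\ n\in\cN).
\]
\end{theorem}

If $g\ge2$ then $\kappa\ge\frac34$. Thus almost every interval exchange of genus at least two is mixing along the squares, and indeed along all integer polynomials of degree at least two.

The method also gives a statement with no growth condition. Weyl \cite{W} proved that for any increasing sequence of integers $n_k$, the orbits of almost every rotation are equidistributed along $n_k$. In \S3 we prove the following analogue.

\begin{announced}
Let $g\ge2$ and let $n_1<n_2<\cdots$ be arbitrary integers. For almost every $\lambda$ and almost every $x$, the sequence $(T^{n_k}x)$ is equidistributed in $I$.
\end{announced}

To study the time $n$, we represent $T$ by towers of height about $n^\kappa$ and compare the floors occupied by $x$ and $T^nx$. In \S1 we show, for each single $n$, that the difference of the two floor numbers cannot concentrate as $\lambda$ and $x$ vary. This is a counting argument. In \S2 we show that only $n^{o(1)}$ values of the difference can produce a correlation. This is harmonic analysis of matrix Riesz products. The rest of this section sets up the reduction.

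We assume $1\le|I|\le2$. Constants $c,C>0$ without subscripts depend only on $\pi$. For vectors $|\cdot|$ is the sup-norm and $\|\cdot\|$ the distance to the integer lattice. For matrices $\|\cdot\|$ is the operator norm. We write $e(\theta)=e^{2\pi i\theta}$ and $\one=(1,\dots,1)$.

\medskip
We use Rauzy--Veech induction with labelled letters (see \cite{Vi}). A finite Rauzy path $\gamma$ from $\pi$ to $\pi'$ has a nonnegative matrix $B\in GL_d(\Z)$. The vectors following $\gamma$ are the $\lambda=B^t\lambda'$ with $\lambda'\in\R_+^\cA$. In particular $B$ determines $\gamma$. For such $\lambda$, the map $S=T_{\pi',\lambda'}$ is the first return map of $T$ to an initial interval $I'$. The return time on $I'_a$ is $h_a$, where $h=B\one$. The \emph{floors}
\[
(a,i)=T^iI'_a\qquad(0\le i<h_a)
\]
partition $I$. Each lies in a single $I_b$, and $B_{ab}$ floors of the tower $a$ lie in $I_b$. The genus of $\pi'$ is $g$, and $BV=V$ if $\pi'=\pi$.

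Fix a loop $\gamma_*$ at $\pi$ whose matrix $B_*$ is positive, and let $r$ be three times its length. Call a time of the induction a \emph{stage} if it is immediately preceded by $\gamma_*$ and immediately followed by $\gamma_*\gamma_*\gamma_*$. Let $\gamma_j$ be the path up to the $j$-th stage and $\cF_j$ the $\sigma$-algebra it generates. Let $h^{(j)}$ be the heights, $H_j=|h^{(j)}|$, and let $\lambda^{(j)}$ be the normalized lengths. These lie in the simplex $\Delta$ of vectors following $\gamma_*^3$.

At stage $j$ all heights are at least $cH_j$, and all floors have length comparable to $1/H_j$. Moreover $H_{j+r}\ge2H_j$, and each tower of stage $j+r$ runs through all floors of stage $j$.

We need the following standard facts (\cite{V1}, \cite{Z}; see also \cite{AF}, \cite{Vi}). Almost every $\lambda$ has infinitely many stages. There are a map $R$ of $\Delta$ and a cocycle $A$ with
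\[
\lambda^{(j+1)}=R\lambda^{(j)},\qquad h^{(j+1)}=A(\lambda^{(j)})h^{(j)}.
\]
The map $R$ preserves an ergodic probability measure $\nu$ equivalent to Lebesgue measure, and $\log\|A^{\pm1}\|\in L^1(\nu)$. Furthermore
\[
\text{the law of $\lambda^{(j)}$ given $\cF_j$ is at most $C\nu$}, \tag{0.3}
\]
\[
j^{-1}\log H_j\ \text{converges almost surely to a positive constant}. \tag{0.4}
\]

Call a set \emph{$\rho$-dense} in an interval if it meets every subinterval of length greater than $\rho$. Let $\eta>0$ be small. By (0.4), for almost every $\lambda$ and all large $n$,
\[
\text{some stage has all its heights in }[n^{\kappa-\eta},n^\kappa], \tag{0.5}
\]
\[
\text{every segment $x,Tx,\dots,T^nx$ is $n^{-1+\eta}$-dense in $I$}. \tag{0.6}
\]
For (0.6), take $j$ with $H_j\ge n^{1-\eta/2}$ and $2H_{j+r}\le n$. The segment then visits every floor of stage $j$.

\medskip
Next we choose test functions. Fix $j_0$ and an atom of $\cF_{j_0}$. Let $f$ be constant on the floors of stage $j_0$, with values in $\mathbb Q(i)$ of modulus at most $1$ which \emph{sum to zero over each tower}. The same values are used for all $\lambda$ in the atom. There are countably many such choices.

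Almost every $T$ is uniquely ergodic \cite{M}, \cite{V1}. So the averages of a continuous function over the towers tend uniformly to its mean. Hence every continuous function of mean zero is a uniform limit of multiples of test functions. By polarization, Theorem \ref{main} reduces to showing that
\[
c_n=\int_If(T^nx)\overline{f(x)}\,dx
\]
tends to zero along $\cN$, for each test function $f$ and almost every $\lambda$ in its atom. From now on we fix $f$ and renumber the stages so that $j_0=0$.

If $\gamma$ extends $\gamma_0$, let $w_a(i)$ be the value of $f$ on the floor $(a,i)$ of $\gamma$, with $w_a(i)=0$ outside $0\le i<h_a$. These words depend only on $\gamma$. So does the set
\[
\cB_\gamma(\ve)=\Big\{s\in\Z:\ \max_{a,b}\Big|\sum_iw_b(i+s)\overline{w_a(i)}\Big|\ge\ve|h|\Big\}. \tag{0.7}
\]
If $x$ lies in the floor $(a,i)$ and $T^nx$ in the floor $(b,i')$, define the \emph{offset} $s_\gamma(x,n)=i'-i$. At every stage $\gamma=\gamma_J$ we have
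\[
|c_n|\le C\ve+\mes\{x:\ s_\gamma(x,n)\in\cB_\gamma(\ve)\}. \tag{0.8}
\]
Indeed, write
\[
c_n=\sum_a\int_{I'_a}\sum_{0\le i<h_a}f(T^{n+i}y)\overline{w_a(i)}\,dy.
\]
For fixed $y$, the segment $(T^{n+i}y)_{0\le i<h_a}$ splits into at most $C$ passages through towers. During a passage through the tower $b$ the offset has a constant value $s$, and the passage contributes exactly the sum in (0.7). This is less than $\ve H_J$ in modulus if $s\notin\cB_\gamma(\ve)$. In any case it is at most the length of the passage. Since $|I'|\le C/H_J$, (0.8) follows.

\section*{(1). Counting Orbit Segments}

In this section we bound the last term of (0.8) on average over $\lambda$. A precedent is Chaika's count of Rauzy matrices having a column of given sum \cite[\S2]{C}. Here we count arbitrary orbit segments, conditionally on the towers.

\begin{lemma}\label{segments}
Fix $\pi'$, a number $\rho>0$ and $\beta\in\Z_{\ge0}^\cA$ with sum $m\ge1$. Consider the pairs $(\lambda',y)$ for which the points $y_k=T_{\pi',\lambda'}^ky$, $0\le k\le m$, are distinct and $\rho$-dense in $I'$, and exactly $\beta_a$ of $y_0,\dots,y_{m-1}$ lie in $I'_a$ for each $a$. These pairs form a set of volume at most $d(m+1)^2\rho^{d+1}$ in $\R^{d+1}$.
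\end{lemma}

\begin{proof}
Rank the points $y_0,\dots,y_m$ from left to right. Fix the rank of $y_0$, the rank of $y_m$, and the interval $I'_a$ containing $y_m$. There are at most $d(m+1)^2$ choices.

The ranks other than that of $y_m$ fall into consecutive blocks of sizes $\beta_a$, in the top order. The ranks other than that of $y_0$ fall into blocks of the same sizes, in the bottom order. The map $y_k\mapsto y_{k+1}$ sends each block of the first kind increasingly onto the corresponding block of the second kind. Hence our choices determine the rank of every $y_k$ and the interval containing it.

Consequently the points $y_k$ and the endpoints of the $I'_a$ are fixed integral linear forms in $(\lambda',y)$, and they occur in a fixed order. The gaps between consecutive ones are integral linear forms with values in $[0,\rho]$. They span the space of all linear forms, since $y$ and each $\lambda'_a$ are sums of gaps. Choose $d+1$ independent ones. Their determinant is a nonzero integer, so the volume is at most $\rho^{d+1}$.
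\end{proof}

The next lemma says that $2g$ of the heights vary freely. Its proof is a discrete form of Veech's zippered rectangle relations \cite{V1}.

\begin{lemma}\label{heights}
For each $\pi'$ there is a set $\cA'$ of $2g$ letters with the following property. Given $H\ge1$ and the values $h_a$, $a\in\cA'$, there are at most $CH^{d-2g}$ paths from $\pi$ to $\pi'$ with $|h|\le H$ having these heights.
\end{lemma}

\begin{proof}
For each $a$, the leftmost floor contained in $I_a$ belongs to the tower $a$; call it $(a,p_a)$. This follows by induction on the path. In one Rauzy step the left endpoint of each base either stays in place or is replaced by its preimage under the current induced map, and in the latter case the new tower runs through the old one.

Write $a^-,a^+$ for the neighbours of $a$ in the top order of $\pi'$, and $a_-,a_+$ for its neighbours in the bottom order. Let $u$ and $v$ be the last letters in these two orders; $u\ne v$ by irreducibility. Let $\ell(F)$ be the floor immediately to the left of the floor $F$. Define an injective partial map $U$ on floors by
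\[
U(b,i)=(b,i+1)\quad(i<h_b-1),\qquad U(v,h_v-1)=(u,0).
\]
We claim that
\begin{align*}
\ell(a,0)&=(a^-,0)&&\text{if $a$ is not first on top},\tag{1.1}\\
\ell(a,i+1)&=U\ell(a,i)&&\text{if }0\le i<h_a-1,\ i\ne p_a,\tag{1.2}\\
\ell(a,h_a-1)&=(a_-,h_{a_-}-1)&&\text{if }p_a\ne h_a-1.\tag{1.3}
\end{align*}
The first rule is clear. If $i\ne p_a$, then $(a,i)$ is not leftmost in any $I_b$. So $T$ is a translation on the union of $(a,i)$ and $F=\ell(a,i)$, and $TF$ adjoins $T(a,i)$ on the left.

If $i<h_a-1$, this gives (1.2) at once unless $F$ is a top floor. In that case $TF\subset I'$ adjoins a floor outside $I'$. Thus $F$ is the top of the tower $v$ and $\ell(a,i+1)=(u,0)$, as claimed.

If $i=h_a-1$, then $T(a,i)=SI'_a$, so $TF\subset I'$. Hence $F$ is a top floor, and (1.3) follows. In particular $p_a=h_a-1$ for the first letter on the bottom. Also $p_a=0$ for the first letter on top.

These rules determine $\ell$ from $\pi',h,p$: use (1.1), (1.2) for $i\le p_a$, and (1.3), (1.2) for $i>p_a$. Hence they determine the order of the floors. As $I_b$ begins at $(b,p_b)$, they also determine $B$, and so the path.

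Put $q=h-p$ and let $b\notin\{u,v\}$. The map $U$ neither enters nor leaves the tower $b$. So the floors sent into this tower by $\ell$ are the lowest $p_{b^+}+1$ floors of the tower $b^+$ and the highest $q_{b_+}-1$ floors of the tower $b_+$. The map $\ell$ is injective and misses only the rightmost floor of $I$. Therefore
\[
p_b+q_b=p_{b^+}+q_{b_+}+\epsilon_b,\qquad\epsilon_b\in\{0,1\}. \tag{1.4}
\]
Define $\tau_b=p_{b^+}-p_b$ for $b\ne u$, and $\tau_u=q_u-q_{u_+}$. By (1.4), $q_{b_+}=q_b-\tau_b+O(1)$ for all $b\ne v$. Summing along the two orders,
\[
p_a=\sum_{x<_ta}\tau_x,\qquad q_a=-\sum_{x<_ba}\tau_x+O(1),\qquad h=-\Omega_{\pi'}\tau+O(1).
\]
Thus the integer vector $\tau\in[-H,H]^\cA$ determines the path up to $C$ choices. Let $\cA'$ index $2g$ independent rows of $\Omega_{\pi'}$. Prescribing $h$ on $\cA'$ leaves at most $CH^{d-2g}$ values of $\tau$.
\end{proof}

\begin{lemma}\label{offset}
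Let $\eta>0$ be small, $n\ge2$, and let $\Gamma$ be the set of paths from $\pi$ with all heights in $[n^{\kappa-\eta},n^\kappa]$. For each $\gamma\in\Gamma$ let $\cB_\gamma$ be any set of at most $M$ integers. Let $E_n$ be the set of $(\lambda,x)$ such that $x,Tx,\dots,T^nx$ is $n^{-1+\eta}$-dense and $s_\gamma(x,n)\in\cB_\gamma$ for some $\gamma\in\Gamma$ followed by $\lambda$. Then
\[
\vol E_n\le C_\eta M\,n^{-\kappa+(2d+4)\eta}. \tag{1.5}
\]
\end{lemma}

\begin{proof}
Put $H=n^\kappa$, $L=2n^{1-\kappa+\eta}$ and $\rho=n^{-1+\eta}$. We discard the null set of $\lambda$ for which $T$ has periodic points.

Fix $\gamma\in\Gamma$. Write $x=T^iy$ and $T^nx=T^{i'}S^my$, where $y\in I'$ and $i,i'$ are the floor numbers. Let $\beta_a$ count the points $y,\dots,S^{m-1}y$ in $I'_a$. Then $1\le m\le L$ and
\[
\langle\beta,h\rangle=n-s_\gamma(x,n). \tag{1.6}
\]
Every point of $x,\dots,T^nx$ lying in $I'$ is one of $y,\dots,S^my$. So the latter are $\rho$-dense in $I'$. For each $i<H$ the map $(\lambda',y)\mapsto(B^t\lambda',T^iy)$ preserves volume. Lemma \ref{segments} gives
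\[
\vol E_n\le CHL^2\rho^{d+1}M\sum_{\gamma\in\Gamma}\max_t\#\{\beta\in\Z^\cA\cap[0,L]^\cA:\ \langle\beta,h\rangle=t\}. \tag{1.7}
\]

Fix $\pi'$ and let $\tilde h$ be the restriction of $h$ to $\cA'$. Fix the coordinates of $\beta$ outside $\cA'$, and subtract one solution from the others. This bounds the maximum in (1.7) by
\[
CL^{d-2g}\,\#\{\xi\in\Z^{\cA'}:\ |\xi|\le L,\ \langle\xi,\tilde h\rangle=0\}.
\]
By Lemma \ref{heights}, the sum in (1.7) is therefore at most $C(HL)^{d-2g}$ times the number of integer solutions of
\[
\xi_1\tilde h_1+\dots+\xi_{2g}\tilde h_{2g}=0,\qquad|\xi_k|\le L,\quad1\le\tilde h_k\le H.
\]
At most $H^{2g}=n^{2g-1}$ solutions have $\xi=0$; this is what dictates the value of $\kappa$. If $\xi_k\ne0$, fix all variables of index other than $k$. The nonzero product $\xi_k\tilde h_k$ is then determined. By the divisor bound, such solutions number at most $C_\eta(HL)^{2g-1}n^\eta$.

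Since $HL=2n^{1+\eta}$, the sum in (1.7) is at most $C_\eta n^{d-1+(d+1)\eta}$. Finally $HL^2=4n^{2+2\eta}/H$, and (1.5) follows.
\end{proof}

\section*{(2). Estimates on Matrix Riesz Products}

We now bound the size of the sets (0.7). For the words $w_a$ of stage $j$, define
\[
P_{j,a}(\theta)=\sum_iw_a(i)e(i\theta),\qquad
\phi_j(\theta)=\max_a\frac{|P_{j,a}(\theta)|}{h^{(j)}_a},\qquad
d\mu_j=\frac1{d\,H_j}\sum_a|P_{j,a}(\theta)|^2\,d\theta.
\]
The measure $\mu_j$ on $[0,1)$ has mass at most $1$.

The first estimate below uses the factorization of tower polynomials and the separation of their frequencies, as Bourgain does for rank one \cite[\S1]{B}. The third is the return word estimate of Bufetov and Solomyak \cite{BS}.

\begin{lemma}\label{basic}
If $j\le J$ and $\Theta$ is an interval of length at most $1/H_j$, then
\[
\mu_J(\Theta)\le C\sup_\Theta\phi_j^2. \tag{2.1}
\]
If every interval of length $1/H_j$ contains at most three of the points $\theta_k$, then
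\[
\sum_k\phi_j(\theta_k)^2\le C. \tag{2.2}
\]
Finally $\phi_{j+1}\le\phi_j$, and
\[
\phi_{j+r}(\theta)\le\big(1-c\|\theta h^{(j)}\|^2\big)\phi_j(\theta). \tag{2.3}
\]
\end{lemma}

\begin{proof}
Each later word is a concatenation of words of stage $j$. This gives the monotonicity of $\phi_j$, and also
\[
P_{J,b}=\sum_aP_{j,a}Q_a,\qquad Q_a(\theta)=\sum_{p\in X_a}e(p\theta),
\]
where $X_a\subset[0,H_J]$ is $cH_j$-separated. By the Montgomery--Vaughan mean value inequality \cite{MV},
\[
\int_\Theta|Q_a|^2\le C|X_a|/H_j\le CH_J/H_j^2.
\]
As $|P_{j,a}|\le H_j\phi_j$, we get (2.1). Inequality (2.2) is the large sieve \cite{MV} applied to each $P_{j,a}$.

For (2.3), let $\zeta(b)$ be the itinerary of the tower $b$ of the loop $\gamma_*$. As $B_*$ is positive, the induced interval of $\gamma_*$ lies in the first interval $I_{a_0}$. So every $\zeta(b)$ begins with $a_0$. Each word of $\zeta^2$ contains each letter at least twice. Hence each word of $\zeta^3$ contains $\zeta(b)a_0$, for every $b$.

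Consider the words obtained from stage $j$ after $\gamma_*^3$. Each is a concatenation of at most $C$ words of stage $j$. For every $b$, it contains two copies of $w_{a_0}$ at distance $(B_*h^{(j)})_b$. Since $B_*\in GL_d(\Z)$, we may choose $b$ with $\|\theta(B_*h^{(j)})_b\|\ge c\|\theta h^{(j)}\|$. Apply $|1+e(t)|\le2-c\|t\|^2$ to these two copies, and the triangle inequality to the rest. This gives the bound (2.3) for these words. The words of stage $j+r$ are concatenations of them.
\end{proof}

Since $f$ sums to zero over each tower, $\phi_j(\theta)\le\phi_0(\theta)\le C_f\|\theta\|$. By (2.1) with $j=0$,
\[
\sup_J\mu_J\{\|\theta\|<t\}\to0\qquad(t\to0). \tag{2.4}
\]

The gain in (2.3) is lost when $\theta h^{(j)}$ is near the lattice. Avila and Forni \cite{AF} showed that this cannot persist for a nonintegral $\theta$, and by \cite{AFS} it fails a positive proportion of the time. We need it to fail almost all the time, for most $\theta$ with respect to $\mu_J$. The difficulty is that $\mu_J$ depends on the future of the induction. Inequality (2.1) replaces it by a majorant depending only on the past.

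\begin{lemma}\label{drift}
For almost every $\lambda$ and every $\ve>0$ there is $\delta>0$ such that
\[
\limsup_{J\to\infty}\frac1J\sum_{j<J}\mu_J\{\theta:\ \|\theta h^{(j)}\|<\delta\}\le\ve. \tag{2.5}
\]
\end{lemma}

\begin{proof}
Suppose first that $\one\notin V$. By Veech \cite{V2}, $V^\perp$ is spanned by a finite set of integer vectors $b$ with $\langle b,\one\rangle\in\{0,\pm1\}$, which are permuted by $B^t$ for every loop at $\pi$. For each $j$, one of them therefore has $\langle b,h^{(j)}\rangle=\pm1$. Hence $\|\theta h^{(j)}\|\ge c\|\theta\|$, and (2.4) gives the result.

Now let $\one\in V$, so that all $h^{(j)}$ lie in $V$. Then $g\ge2$. Otherwise $V$ would be spanned by $\one$ and the column of $\Omega_\pi$ belonging to the first top letter, which takes two values. The antisymmetric matrix $\Omega_\pi$ would have only two distinct rows, making $\pi$ a rotation.

Write $A_m(z)=A(R^{m-1}z)\cdots A(z)$ for $z\in\Delta$. Let $E^{cs}(z)$ be the space of vectors in $V$ with nonpositive Lyapunov exponent. By Forni \cite{F} it has dimension $g<2g-1$. By \cite[Theorem 5.1]{AF}, any given affine line in $V$ not containing $0$ then misses $E^{cs}(z)$ for almost every $z$.

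Let $\mathcal E$ be the compact family of $2$-planes in $V$ containing a nonzero nonnegative vector. Such a vector is never in $E^{cs}(z)$. Hence for each $E\in\mathcal E$ the angle between $E$ and $E^{cs}(z)$ is almost surely positive. This angle is continuous in $E$, uniformly in $z$. By compactness, the probability that it is less than $t$ tends to zero with $t$, uniformly on $\mathcal E$.

Let $3\chi$ be the least positive exponent on $V$. By Oseledets' theorem, the span of the singular directions of $A_m(z)|_V$ with singular value above $e^{2\chi m}$ converges to the orthogonal complement of $E^{cs}(z)$. Say that $A_m(z)$ \emph{expands} $E$ if $|A_m(z)v|\ge e^{\chi m}|v|$ for all $v\in E$. For large $m$ we obtain
\[
\nu\{z:\ A_m(z)\text{ does not expand }E\}\le\ve\qquad\text{for all }E\in\mathcal E. \tag{2.6}
\]
Put $\Lambda=1+\int\log\max_\pm\|A^{\pm1}\|\,d\nu$ and $a_j=\log\max_\pm\|A_m(\lambda^{(j)})^{\pm1}\|$. By the $L^1$ and pointwise ergodic theorems, we can fix $m$ so large that also, almost surely,
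\[
\lim_{J\to\infty}\frac1J\sum_{j<J}(a_j+\chi m)\,1_{\{a_j>\Lambda m\}}\le\ve m. \tag{2.7}
\]

Divide $[0,1)$ into $H_j$ equal intervals $\Theta$. As $\theta$ ranges over $\Theta$, at most $C$ integer vectors $k$ come within distance $\frac12$ of $\theta h^{(j)}$. For each such $k\in V$, choose a plane in $\mathcal E$ containing $h^{(j)}$ and $k$, depending only on these two vectors. Call $\Theta$ \emph{unexpanded} if $A_m(\lambda^{(j)})$ fails to expand one of its planes. Let $W_j$ be the union of the unexpanded intervals, and put
\[
Z_j=\sum_{\Theta\text{ unexpanded}}\sup_\Theta\phi_j^2.
\]
By (2.2), $Z_j\le C$. The function $\phi_j$ and the planes are $\cF_j$-measurable, so (0.3), (2.2) and (2.6) give $\mathbb E[Z_j\mid\cF_j]\le C\ve$. Also $Z_j$ is $\cF_{j+m}$-measurable. Apply the strong law for bounded martingale differences in each residue class modulo $m$. With (2.1), this gives almost surely
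\[
\limsup_{J\to\infty}\frac1J\sum_{j<J}\mu_J(W_j)\le C\limsup_{J\to\infty}\frac1J\sum_{j<J}Z_j\le C\ve. \tag{2.8}
\]

Choose $\delta_1\le\frac12e^{-\Lambda m}$ smaller than the distance from $V$ to $\Z^\cA\setminus V$. Put
\[
\delta_0=e^{-\Lambda m}\delta_1,\qquad Y_j(\theta)=\log^+\frac{\delta_0}{\|\theta h^{(j)}\|}.
\]
The matrices and their inverses are integral, so $\|\theta h^{(j+m)}\|\ge e^{-a_j}\|\theta h^{(j)}\|$. Thus always $Y_{j+m}\le Y_j+a_j$.

Suppose that $a_j\le\Lambda m$ and $\theta\notin W_j$. If $\|\theta h^{(j)}\|>\delta_1$, then $Y_{j+m}=0$. Otherwise $\theta h^{(j)}=k+v$ with $k\in\Z^\cA\cap V$ and $|v|\le\delta_1$. The vector $v$ lies in an expanded plane, and its image has norm at most $\frac12$. Hence $\|\theta h^{(j+m)}\|\ge e^{\chi m}|v|$. In both cases $Y_{j+m}\le\max(Y_j-\chi m,0)$.

It follows that, for all $j$ and $\theta\ne0$,
\[
\chi m\,1_{\{Y_j\ge\chi m\}}\le Y_j-Y_{j+m}+(a_j+\chi m)1_{\{a_j>\Lambda m\}}+(\Lambda+\chi)m\,1_{W_j}.
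\]
By (2.4), after removing a fixed neighbourhood of $0$ of $\mu_J$-measure at most $\ve$, the functions $Y_0,\dots,Y_{m-1}$ are bounded. Sum over $j<J$, integrate against $\mu_J$, and use (2.7), (2.8). We get (2.5) with $\delta=e^{-\chi m}\delta_0$ and with $C\ve$ in place of $\ve$.
\end{proof}

Let $\mathcal D_i$ be the partition of $[0,1)$ into dyadic intervals of length $2^{-i}$. Call a measure $\mu$ \emph{$(\ve,\delta)$-diffuse at scale $i$} if
\[
\mu\Big(\bigcup_{D\in\mathcal D_i}\Theta_D\Big)\le\ve
\]
for every choice of intervals $\Theta_D\subset D$ of length at most $\delta2^{-i}$. It is a known principle that non-concentration at most scales leaves few large Fourier coefficients; see \cite{H}, \cite{RS}, \cite{Kh}. For coefficients of a fixed size there is a short martingale proof.

\begin{lemma}\label{few}
Let $\mu$ have mass at most $1$ and be $(\ve,\delta)$-diffuse at all but $b$ of the scales $1,\dots,N$. Let $|\psi|\le1$. Then the number of integers $|s|\le2^{N-2}$ with
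\[
\Big|\int\psi(\theta)e(s\theta)\,d\mu\Big|\ge4\ve \tag{2.9}
\]
is at most $2^b(2N+2)^K$, where $K$ depends only on $\ve$ and $\delta$.
\end{lemma}

\begin{proof}
Put $\tau=\ve^{3/2}\delta/4$, and choose $m$ with $4\cdot2^{-m}\le\tau$. Let $M^s_i$ be the conditional expectation of $\psi(\theta)e(s\theta)$ on $\mathcal D_i$ with respect to $\mu$. Call $i$ \emph{active} for $s$ if $\|M^s_{i+m}-M^s_i\|_{L^2(\mu)}>\tau$. By orthogonality of martingale differences, each $s$ has at most $K=\lceil m/\tau^2\rceil$ active scales. Sort the $s$ satisfying (2.9) into at most $(N+1)^K$ classes, according to their sets of active scales in $[1,N]$.

Let $s\ne s'$ be in one class. Put $t=s'-s$ and define $i\in[1,N]$ by $2^{i-2}<|t|\le2^{i-1}$. We claim that $i$ is active or not diffuse.

If $i$ is not active, then from $|M^{s'}_{i+m}-e(t\theta)M^s_{i+m}|\le\tau$ we get
\[
\|M^{s'}_i-e(t\theta)M^s_i\|_{L^2(\mu)}\le3\tau. \tag{2.10}
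\]
By (2.9), the intervals $D\in\mathcal D_i$ on which $|M^s_i|\ge2\ve$ have total mass at least $2\ve$. For $\theta,\theta'\in D$ we have $|e(t\theta)-e(t\theta')|\ge2^i|\theta-\theta'|$. So in each such $D$, the set where $|M^{s'}_i-e(t\theta)M^s_i|\le\ve\delta$ has diameter at most $\delta2^{-i}$. If $i$ were diffuse, the left side of (2.10) would be at least $\ve^{3/2}\delta=4\tau$. This proves the claim.

Thus the distances within a class lie in at most $b+K$ of the ranges $(2^{i-2},2^{i-1}]$. Such a set has at most $2^{b+K}$ elements. Indeed, cutting it at the midpoint of its convex hull removes the largest range from both halves, and we proceed by induction.
\end{proof}

\begin{lemma}\label{size}
For almost every $\lambda$ and all $\ve,\eta>0$, we have $|\cB_{\gamma_J}(\ve)|\le H_J^\eta$ for all large $J$.
\end{lemma}

\begin{proof}
The sum in (0.7) equals
\[
\int P_{J,b}\overline{P_{J,a}}\,e(-s\theta)\,d\theta=d\,H_J\int\psi(\theta)e(-s\theta)\,d\mu_J
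\]
with $|\psi|\le1$, and it vanishes for $|s|\ge H_J$. Put $\ve'=\ve/4d$ and $N=\lceil\log_2H_J\rceil+2$. By Lemma \ref{few} and (0.4), it suffices to prove the following. For every $\eta'>0$ there is $\delta'>0$ such that, for large $J$, the measure $\mu_J$ is $(\ve',\delta')$-diffuse at all but $\eta'J$ scales $i\le N$.

Take $\delta$ from Lemma \ref{drift}, applied with a small number $\ve_1$. Let $k$ be large in terms of $\delta$ and $\ve'$. Choose $k'\ge k+r$ such that $H_{j+k}/H_{j+k'}\le\delta/2$ for all $j$.

Call $\theta$ \emph{$j$-resonant} if $\|\theta h^{(l)}\|<\delta$ for at least half of the $l\in[j,j+k)$. Call a stage $1\le j\le J-k'$ \emph{good} if the $j$-resonant set has $\mu_J$-measure at most $\ve'/2$ and $H_{j+k'}/H_{j-1}\le1/\delta'$. By (2.5) and Markov's inequality, the first condition fails for at most $8\ve_1J/\ve'$ stages when $J$ is large. By the ergodic theorem, the second fails for at most $\ve_1J$ stages if $\delta'$ is small enough.

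Attach to each scale $i$ the first stage $j$ with $H_j\ge2^i$. Suppose this stage is good. Let $\Theta_D\subset D\in\mathcal D_i$ have length at most $\delta'2^{-i}\le1/H_{j+k'}$. The intervals $\Theta_D$ consisting entirely of $j$-resonant points have total mass at most $\ve'/2$.

On any other $\Theta_D$, we have $\|\theta h^{(l)}\|\ge\delta/2$ throughout, for at least $k/2$ values $l\in[j,j+k)$. At least $k/2r$ of these lie in one class modulo $r$. By (2.3),
\[
\phi_{j+k'}\le(1-c\delta^2)^{k/2r}\phi_j\quad\text{on }\Theta_D.
\]
Apply (2.1) at stage $j+k'$ and (2.2) at stage $j$; the latter applies since $|D|\ge1/H_j$. These intervals have total mass at most $C(1-c\delta^2)^{k/r}\le\ve'/2$. Hence the scale $i$ is diffuse.

At most $1+\log_2\|A(\lambda^{(j-1)})\|$ scales are attached to a stage $j\ge1$. This function is integrable. By the ergodic theorem, the stages in $[1,J-k']$ that are not good therefore carry at most $\eta'J/2$ scales, provided $\ve_1$ was chosen small enough. By (0.4), only $o(J)$ scales $i\le N$ are attached to stages outside $[1,J-k']$.
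\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\ve>0$, and choose a small $\eta>0$ with $\kappa-(2d+5)\eta\ge\alpha$. For each $n$, apply Lemma \ref{offset} with $M=n^\eta$. Take $\cB_\gamma=\cB_\gamma(\ve)$ if $\gamma$ extends $\gamma_0$ and this set has at most $M$ elements, and $\cB_\gamma=\emptyset$ otherwise. By (0.2) and (1.5),
\[
\sum_{n\in\cN}\vol E_n<\infty.
\]
So for almost every $\lambda$, the measures of the sections $E_n^\lambda=\{x:(\lambda,x)\in E_n\}$ tend to zero along $\cN$.

Use (0.8) at the stage provided by (0.5). By (0.6) and Lemma \ref{size}, for almost every $\lambda$ and all large $n$,
\[
|c_n|\le C\ve+\mes E_n^\lambda.
\]
Letting $\ve\to0$ along a sequence, we conclude that $c_n\to0$ along $\cN$.
\end{proof}

\section*{(3). Further Comments and an Application to Equidistribution}

\noindent{\bf (1).} The null set in Theorem \ref{main} must depend on $\cN$. Almost every $T$ has a rigidity sequence, and a thin subsequence of it satisfies (0.2).

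\medskip
\noindent{\bf (2).} By Katok's theorem, $\kappa$ cannot be replaced by a number greater than $1$. We do not know whether it can be replaced by $1$. In genus one, for instance for three intervals, Theorem \ref{main} covers polynomials of degree at least three but not the squares.

\medskip
\noindent{\bf (3).} Lemma \ref{offset} also turns the Ces\`aro rates of \cite{AFS} into a rate at each single time. Let $g\ge2$. By \cite[Theorem 1.1]{AFS} there are $b_1,b_2>0$ such that, for almost every $\lambda$,
\[
\Big|\sum_{k<N}e(k\theta)F(T^kx)\Big|\le C_\lambda\|F\|_{\rm Lip}\,\|\theta\|^{-b_1}N^{1-b_2} \tag{3.1}
\]
for all Lipschitz $F$, all $x$ and $N$, and all $\theta\notin\Z$.

Outside $C_f$ intervals of length $t$, our step function $f$ agrees with some $F$ having $|F|\le1$ and $\|F\|_{\rm Lip}\le C/t$. These intervals meet at most $C_f(tH_J+1)$ floors of stage $J$. Use (3.1) for $\|\theta\|\ge t$, and $\phi_J(\theta)\le C_ft$ for $\|\theta\|<t$. Taking for $t$ a small negative power of $H_J$, we get
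\[
\sup_\theta\phi_J(\theta)\le H_J^{-b}\qquad\text{for large }J,
\]
with $0<b<1$ depending only on $\pi$. By Parseval's identity, the squares of the sums in (0.7) add up over $s$ to at most $H_J^{3-2b}$. Hence
\[
|\cB_{\gamma_J}(H_J^{-b/2})|\le d^2H_J^{1-b}.
\]
Repeat the proof of Theorem \ref{main} with the sets $\cB_\gamma(|h|^{-b/2})$, with $M=d^2n^{\kappa(1-b)}$ and with $\eta$ small. This gives $0<\sigma<1$ and sets $E_n$ such that, for almost every $\lambda$ and all $n\ge1$,
\[
|c_n|\le C_{f,\lambda}\,n^{-\sigma}+\mes E_n^\lambda,\qquad\vol E_n\le Cn^{-\sigma}. \tag{3.2}
\]

\medskip
\noindent{\bf (4).} Let $n_1<n_2<\cdots$ be any integers, and put $F_N=\frac1N\sum_{k\le N}f\circ T^{n_k}$. Since $n_l-n_k\ge l-k$, (3.2) gives
\[
\|F_N\|_2^2\le C_{f,\lambda}N^{-\sigma}+R_N(\lambda),\qquad
R_N(\lambda)=\frac2{N^2}\sum_{k<l\le N}\mes E^\lambda_{n_l-n_k},
\]
and $\int R_N\,d\lambda\le CN^{-\sigma}$.

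Take $N_i=i^D$ with an integer $D>1/\sigma$. Then $\sum_i\|F_{N_i}\|_2^2<\infty$ for almost every $\lambda$, so $F_{N_i}(x)\to0$ for almost every $x$. As $f$ is bounded and $N_{i+1}/N_i\to1$, we get $F_N(x)\to0$. There are countably many test functions, and their multiples approximate uniformly every continuous function of mean zero. This proves

\begin{theorem}
Let $g\ge2$ and let $n_1<n_2<\cdots$ be arbitrary integers. For almost every $\lambda$ and almost every $x$, the sequence $(T^{n_k}x)$ is equidistributed in $I$.
\end{theorem}

\end{document}
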